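\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title{$\ell_p$-norm Regression and Linear Programming\\ at the Cost of Least Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve $\ell_p$-regression, $\min\|x\|_p$ subject to $A^\top x=b$ with $A\in\R^{m\times n}$, to relative accuracy $\eps$ in randomized time $(mn^{1+o(1)}+n^\omega)\,\mathrm{polylog}(m/\eps)$. The bound is uniform over $p\in[1,\infty]$ and holds whatever the value of the matrix multiplication exponent $\omega$. Up to the factor $n^{o(1)}$, it matches the best known time for least squares on a dense matrix of the same shape.

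The same bound holds for overconstrained regression, for linear programs with $m$ constraints and $n$ variables, and for sums of convex Lipschitz losses of linear forms. It improves on the $\Ot_p(m^{\max\{\omega,7/3\}})$ time of [Adil-Kyng-Peng-Sachdeva SODA'19] for $1<p<\infty$, and on the $\Ot(mn+n^{2.5})$ time of [van den Brand et al.\ STOC'21] for $\ell_1$-regression and linear programming.

The algorithm inverts only polylogarithmically many matrices. Each inverse is used to set up a matrix game whose solution does the work of a long sequence of interior point steps. We solve this game in almost-linear time without forming its matrix.
\end{abstract}

\section{Introduction}

Least squares is the benchmark for other regression problems. For a dense matrix $A\in\R^{m\times n}$ with $m\ge n$, sketching and preconditioning solve it to high accuracy in $\Ot(mn+n^\omega)$ time \cite{NN13,CLM15}.\footnote{$\Ot(\cdot)$ hides factors polylogarithmic in $m/\eps$, and $\Ot_p(\cdot)$ also hides a dependence on $p$. As usual, $n^\omega$ stands for the cost of multiplying or inverting $n\times n$ matrices. The current bound is $\omega\le 9/4$ \cite{Ope26}. We do not use it.} This is the time to read the matrix plus the time to invert one $n\times n$ matrix. Nonlinear objectives are usually minimized through a polynomially long sequence of weighted least squares problems. The standard test case is $\ell_p$-norm regression,
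\begin{equation}\tag{$*$}\label{eq:main}
\min_{x\in\R^m:\ A^\top x=b}\|x\|_p ,
\end{equation}
together with its overconstrained form
\begin{equation}\tag{$**$}\label{eq:over}
\min_{x\in\R^n}\|Ax-d\|_p .
\end{equation}
The cases $p=1$ and $p=\infty$ capture linear programming.

For fixed $1<p<\infty$, Adil, Kyng, Peng and Sachdeva \cite{AKPS19} solve \eqref{eq:main} with $\Ot_p(m^{|p-2|/(2p+|p-2|)})$ linear systems. By maintaining an inverse along this sequence, they obtain the running time $\Ot_p(m^{\max\{\omega,7/3\}})$. This matched least squares on square matrices for the value of $\omega$ known at the time, but it no longer does. For linear programs and $\ell_1$-regression, the best bounds we know of are about $m^\omega$ \cite{CLS19,JSWZ21} and $\Ot(mn+n^{2.5})$ \cite{BLL21}. Both exceed the cost of least squares by a polynomial factor when $m=n^c$ with $1<c<3/2$.

\subsection{Contributions}

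\paragraph{Regression at the Cost of Least Squares.} We close these gaps for all $p$ and all shapes of $A$.

\begin{theorem}\label{thm:main}
Let $A\in\R^{m\times n}$ have rank $n$, let $p\in[1,\infty]$, and let $\eps\in(0,1/2)$. With high probability, we can find a feasible point of \eqref{eq:main}, or of \eqref{eq:over}, whose objective is at most $1+\eps$ times the optimum, in time
\[\Ot\big(mn^{1+o(1)}+n^\omega\big).\]
The hidden factors depend neither on $p$ nor on the condition number of $A$.
\end{theorem}

For $m\ge n^{\omega-1}$ this is almost linear in the size of a dense input. The term $n^\omega$ cannot be lowered without a faster algorithm for dense linear systems, which are the case $m=n$. The paper \cite{AKPS19} measures error in the $p$-th power of the norm. To get that guarantee, replace $\eps$ by $\eps/(2p)$.

\paragraph{Polylogarithmically Many Inversions.} The term $n^\omega$ pays for $\Ot(1)$ products and inversions of matrices with $\Ot(n)$ rows and columns. Everything else takes $\Ot(mn^{1+o(1)})$ time. No inverse is maintained under updates.

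\paragraph{Convex Losses and Linear Programs.} Theorem~\ref{thm:main} follows from a more general result, stated formally as Theorem~\ref{thm:refine}.

\begin{theorem}[Informal]
A sum of $m$ convex Lipschitz functions of linear forms in $n$ variables can be minimized to high accuracy in time $\Ot(mn^{1+o(1)}+n^\omega)$.
\end{theorem}

In particular, this covers linear programs (Corollary~\ref{cor:lp}). For $m=n^{5/4}$, for example, their running time drops from $n^{5/2}$ to $n^{9/4+o(1)}$.

\paragraph{Limitations.} We count operations on real numbers and do not analyze bit complexity. We do not exploit sparsity. Our iterations use a whole inverse, so we do not reduce the number of calls to a solver that handles one right-hand side at a time. In particular, we obtain nothing new for flow problems.

\subsection{Comparison to Previous Works}

\paragraph{Algorithms for $\ell_p$-Regression.} Jambulapati, Liu and Sidford \cite{JLS22} solve \eqref{eq:over} for $p\ge2$ with $\Ot_p(n^{(p-2)/(3p-2)})$ linear systems. Jambulapati, Lee, Liu and Sidford \cite{JLLS24} use sparsification to solve \eqref{eq:over} for $1<p\le2$, and \eqref{eq:main} for $2\le p<\infty$, in time $\Ot_p(\mathrm{nnz}(A)+n^{\omega_0})$. Here $\omega_0\ge\max\{\omega,13/6\}$ is the exponent of the interior point method of \cite{LSZ19}. In those ranges their result is better than ours on sparse matrices. Comparably small sparsifiers do not exist for \eqref{eq:over} with $p>2$, or for one-sided constraints.

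\paragraph{Linear Programming.} The algorithms of \cite{CLS19,LSZ19,JSWZ21} take time $m^\omega$ plus terms that matter when $\omega$ is small. The bibliography of \cite{SZ26} lists a recent manuscript titled \emph{Solving linear programs in the matrix multiplication time}, which we have not seen. Its title suggests that it removes these terms, so we claim no priority for $m=\Theta(n)$. For tall matrices, the closest works are \cite{BLSS20,BLL21}, which spend about $n^2$ time on each of $\sqrt n$ iterations. We borrow their idea of finding large coordinates with a sketch and then computing them exactly, so that the sketch can be reused.

\paragraph{Rescaling and Reweighting.} Our outer loop alternates a first-order method with a change of geometry, as rescaling algorithms do \cite{Chu15,HR17}. Lewis weights were introduced into linear programming by Lee and Sidford \cite{LS19}. Our way of dealing with half of the remaining rows at a time is reminiscent of \cite{CLM15}. Refining a separable convex objective by piecewise linear interpolation goes back at least to \cite{HS90}.

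\paragraph{Matrix Games.} Carmon, Jin, Sidford and Tian \cite{CJST20} showed that simplex games are much easier when the rows and columns of the matrix are bounded in $\ell_2$. Their result suggested our approach, but their algorithm needs the entries of the matrix. Proximal methods are combined with approximate matrix-vector products in \cite{CJJS24,KOS26}. Our recursion nests proximal point steps \cite{Roc76} in the manner of recursive preconditioning \cite{ST14}.

\section{Technical Overview}

\paragraph{Iterative Refinement by Interpolation.} As in \cite{AKPS19}, we repeatedly solve a residual problem that removes a constant fraction of the error. We obtain ours by interpolating each loss at geometrically spaced points around its current argument. The result is an $\ell_1$-regression problem with a linear term, with $\Ot(m)$ rows and the same $n$ variables.

\paragraph{Long Steps as Games.} To solve the residual problem, we maintain a \emph{rounding} of its set of $\Gamma$-optimal points. It consists of a tolerance $\alpha_i$ for each row, and a matrix $B$ with $\Ot(n)$ rows such that the set lies in an $\ell_1$ ball in the coordinates $u=Bx$. Halving $\Gamma$ reduces to $O(\log m)$ games between two $\ell_1$ balls. Their matrix $C$ is a multiple of $\mathrm{Diag}(\alpha)^{-1}AB^+$, and its rows have Euclidean norm at most $1$. Accuracy about $1/n$ suffices, because errors smaller than the tolerances can be absorbed.

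\paragraph{Solving the Game Without Its Matrix.} We cannot afford the product $AB^+$, nor the roughly $n$ exact matrix-vector products that a first-order method would use. Instead we organize the method as a recursion. For each scale $\sigma\le n$, it needs about $n/\sigma$ products, each with relative accuracy $1/\sigma$. We compute such a product in $\Ot(m\sigma)$ time, so each scale costs about $mn$ in total.

Randomized rounding makes the input of a product sparse. To find the large entries of the output quickly, we also need its other entries to have small Euclidean norm. We enforce this with two quadratic penalties that vanish at the solution. The penalty for the primal player only looks at a sample of $\Ot(n)$ rows, and a union bound over integer vectors shows that this controls all $m$ rows.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} The matrix $A\in\R^{m\times n}$ has rank $n$ and rows $a_i^\top$. Products, quotients, absolute values and inequalities of vectors are entrywise. We write $t_+=\max\{t,0\}$, $B^+$ for the pseudoinverse, $f^*$ for the convex conjugate, and $\cT=mn^{1+o(1)}+n^\omega$. Arithmetic, comparisons, rounding, $\exp$ and $\log$ have unit cost. An event holds \emph{with high probability} (whp) if it fails with probability at most $(\eps/m)^c$, for a constant $c$ of our choice. We take union bounds over $\poly(m/\eps)$ such events without comment.

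We use three standard tools, proved in Appendix~\ref{app}. The first is $\ell_1$ row sampling, due to Cohen and Peng \cite{CP15}.

\begin{lemma}\label{lem:lewis}
There is $k_0=\Ot(n)$, $k_0\ge n$, with the following property. Given a matrix $N$ with $n$ columns and at most $m$ rows, we can whp compute in $\Ot(mn+n^\omega)$ time a matrix $B$ with $k_0$ rows and numbers $\ell_i\ge0$ with $\sum_i\ell_i\le k_0$, such that for all $\delta$ (with $0/0=0$),
\[
\tfrac12\|N\delta\|_1\le\|B\delta\|_1\le2\|N\delta\|_1,\qquad
\sum_i\frac{(N\delta)_i^2}{\ell_i}\le2\|B\delta\|_2^2,\qquad
|(N\delta)_i|\le2\ell_i\|B\delta\|_2 .
\]
\end{lemma}

For a closed convex function $h$, the \emph{Fenchel gap} $\cG(x,\theta)=h(x)+h^*(\theta)-\theta^\top x$ is nonnegative and convex in $x$.

\begin{lemma}\label{lem:fenchel}
If $h$ is $(1/s)$-strongly convex with respect to $\|\cdot\|_1$, then:
\begin{enumerate}
\item[(a)] $\|x-\nabla h^*(\theta)\|_1^2\le2s\,\cG(x,\theta)$;
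\item[(b)] $\sqrt{\cG(x,\theta')}\le\sqrt{\cG(x,\theta)}+\sqrt{s/2}\,\|\theta'-\theta\|_\infty$;
\item[(c)] $\cG(x,\theta')+\cG(x',\theta)=\cG(x,\theta)+\cG(x',\theta')+(\theta'-\theta)^\top(x'-x)$.
\end{enumerate}
\end{lemma}

Call $\Psi(z)=\sum_i\psi_i(z_i)$ \emph{simple} if each $\psi_i$ is convex and piecewise linear, with $\Ot(1)$ given pieces, on a closed interval containing $0$, and is $+\infty$ elsewhere.

\begin{lemma}\label{lem:reg}
Let $\Psi$ be a simple function of $O(m)$ variables, and let $R,\xi>0$. There is a closed convex $h$ with domain $\{z:\Psi(z)<\infty,\ \|z\|_1\le R\}$, on which $\Psi-\xi\le h\le\Psi$. It is $(1/s)$-strongly convex with respect to $\|\cdot\|_1$ for $s=\Ot(R^2/\xi)$, and $\nabla h^*$ can be evaluated in $\Ot(m)$ time.
\end{lemma}

\section{Main Iterative Algorithm}

\begin{theorem}\label{thm:refine}
Let $f_1,\dots,f_m:\R\to\R$ be convex and $L$-Lipschitz, each computable in constant time. Suppose that $\Phi(x)=\sum_if_i(a_i^\top x)$ has a minimizer $x^\star$ with $\|Ax^\star\|_\infty\le R$. Given $L$ and $R$, we can whp find $x$ with $\Phi(x)\le\Phi(x^\star)+\eps LR$ in time $\Ot(\cT)$.
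\end{theorem}

We reduce the theorem to $O(\log(m/\eps))$ instances of the following problem, which Theorem~\ref{thm:residual} solves in time $\Ot(\cT)$.

\begin{definition}[Residual Problem]
Let $F(x)=c^\top x+\|Ax-b\|_1$ have minimum $F^\star$. We are given $\Gamma_0>0$ such that
\begin{equation}\label{eq:promise}
\|b\|_1\le\Gamma_0,\qquad F(0)\le F^\star+\Gamma_0,\qquad \|Ax\|_1\le2(F(x)-F^\star)+\Gamma_0\ \text{ for all }x.
\end{equation}
An \emph{$\eps$-approximate solution} is a point $x$ with $F(x)\le F^\star+\eps\Gamma_0$.
\end{definition}

\begin{lemma}\label{lem:interp}
Let $f$ be convex and $2$-Lipschitz, let $t\in\R$, and let $\bar R=2^j\delta_0$ with $\delta_0>0$ and $j\in\mathbb N$. Let $\tilde f$ interpolate $\Delta\mapsto f(t+\Delta)$ linearly between the nodes $0,\pm\delta_0,\pm2\delta_0,\pm4\delta_0,\dots,\pm\bar R$, and continue with slopes $\pm4$ outside $[-\bar R,\bar R]$. Then $\tilde f$ is convex, and
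\begin{align*}
\tilde f(\Delta)&\ge f(t+\Delta)+2(|\Delta|-\bar R)_+&&\text{for all }\Delta,\\
\tilde f(\Delta/2)&\le\tfrac12\big(f(t)+f(t+\Delta)\big)+2\delta_0&&\text{for }|\Delta|\le\bar R.
\end{align*}
\end{lemma}
\begin{proof}
Convexity and the first inequality hold because chords of $f$ lie above $f$ and have slopes in $[-2,2]$. For $|\Delta|<\delta_0$, the second inequality follows from the Lipschitz bound. Otherwise there is a node $\tau$ between $\Delta/2$ and $\Delta$. Convexity of $\tilde f$ and then of $f$ gives
\[
\tilde f(\Delta/2)-f(t)\le\tfrac{\Delta}{2\tau}\big(f(t+\tau)-f(t)\big)\le\tfrac12\big(f(t+\Delta)-f(t)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refine}]
Rescale so that $L=R=1$, and add $(|t|-1)_+$ to each $f_i(t)$. This does not change the minimum $\Phi^\star$ or the minimizer $x^\star$, and the losses are now $2$-Lipschitz. We have $\Phi(0)\le\Phi^\star+m$. Any $x$ with $\Phi(x)\le\Phi^\star+m$ satisfies $\|Ax\|_\infty\le m+1$, since the added penalties sum to at most $m$.

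Take $\delta_0=\eps/(12m)$ and $\bar R=2^j\delta_0\in[m+2,2m+4]$. Start from $x=0$. At a point $x$ with $\Phi(x)\le\Phi^\star+m$, apply Lemma~\ref{lem:interp} to each $f_i$ at $t=a_i^\top x$, and let $\tilde\Phi(\delta)=\sum_i\tilde f_i(a_i^\top\delta)$.

Each $\tilde f_i(\Delta)$ is an affine function plus $\sum_\tau h_{i\tau}|\Delta-\tau|$, where $\tau$ ranges over the nodes, $h_{i\tau}\ge0$ and $\sum_\tau h_{i\tau}=4$. So, up to a constant, $\tilde\Phi(\delta)=c^\top\delta+\|A'\delta-b'\|_1$, where $A'$ has $\Ot(m)$ rows and rank $n$, and $\|b'\|_1\le4m\bar R$. We have $\Phi^\star\le\min\tilde\Phi\le\tilde\Phi(0)\le\Phi^\star+m$. The first inequality of the lemma gives
\[
\|A'\delta\|_1=4\|A\delta\|_1\le4m\bar R+2(\tilde\Phi(\delta)-\Phi^\star).
\]
Hence \eqref{eq:promise} holds with $\Gamma_0=6m\bar R$.

Minimize $\tilde\Phi$ to additive error $m\delta_0$, obtaining $\delta$. The second inequality of the lemma, at $\Delta=a_i^\top(x^\star-x)$, gives
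\[
\Phi(x+\delta)-\Phi^\star\le\tilde\Phi(\delta)-\Phi^\star\le\tfrac12(\Phi(x)-\Phi^\star)+3m\delta_0 .
\]
Replace $x$ by $x+\delta$ and repeat. Since $3m\delta_0=\eps/4$, the error stays at most $m$, and it is at most $\eps$ after $O(\log(m/\eps))$ steps.
\end{proof}

\section{Solving the Residual Problem}

\begin{theorem}\label{thm:residual}
We can whp find an $\eps$-approximate solution of the residual problem in time $\Ot(\cT)$.
\end{theorem}

Write $r(x)=Ax-b$. Fix an integer $J=O(\log(m/\eps))$ with $2^J\ge320Jm/\eps$. Let $T=\lfloor\log_2m\rfloor+1$ and $\Lambda=2^{14}JT^2$, and let $k$ be the least power of two with $k\ge Tk_0$.

We alternate between two kinds of objects. Section~\ref{sec:round} assembles \emph{centers} into a \emph{rounding}. Section~\ref{sec:center} uses a rounding, and the oracle of Section~\ref{sec:oracle}, to compute centers at half the scale.

\subsection{Centers and Roundings}\label{sec:round}

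A pair $(x,\alpha)$ is \emph{$\gamma$-good} if $\alpha\ge|r(x)|$ and $c^\top x+\|\alpha\|_1\le F^\star+\gamma$. This implies $F(x)\le F^\star+\gamma$. An average of $\gamma$-good pairs is $\gamma$-good.

\begin{definition}[Center]
A \emph{$\gamma$-center} for a nonempty set $I\subseteq[m]$ is a $\gamma$-good pair $(x,\alpha)$ together with a vector $\beta\ge0$ such that:
\begin{enumerate}
\item[(C1)] $\|\beta\, r(x')\|_1\le2(F(x')-F^\star)+\gamma$ for all $x'$;
\item[(C2)] $\alpha_i\beta_i\ge\gamma/(256J|I|)$ for at least three quarters of the $i\in I$.
\end{enumerate}
\end{definition}

\begin{definition}[Rounding]
A \emph{$\Gamma$-rounding} is a $\Gamma$-good pair $(x,\alpha)$ with $\alpha>0$, together with $B\in\R^{k\times n}$, such that for $L=\Lambda k/\Gamma$:
\begin{enumerate}
\item[(R1)] $\|B(x'-x)\|_1\le F(x')-F^\star+\Gamma$ for all $x'$;
\item[(R2)] for all $\delta$,
\[
\Big\|\frac{A\delta}{\alpha}\Big\|_\infty\le L\|B\delta\|_2,\qquad
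\Big\|\frac{A\delta}{\alpha}\Big\|_2^2\le\frac mkL^2\|B\delta\|_2^2,\qquad
\Big\|\frac{A\delta}{\alpha}\Big\|_1\le\frac mkL\|B\delta\|_1 .
\]
\end{enumerate}
\end{definition}

\begin{algorithm}[h]
\caption{$\textsc{Round}(\gamma)$}
\begin{algorithmic}[1]
\State $I_1\gets[m]$
\For{$j=1,2,\dots$ while $I_j\ne\emptyset$}
\State Compute a $\gamma$-center $(x^j,\alpha^j,\beta^j)$ for $I_j$
\State Apply Lemma~\ref{lem:lewis} to the matrix $N_j$ with rows $\beta^j_ia_i^\top$, $i\in I_j$, obtaining $B_j$ and $\ell$
\State $I_{j+1}\gets I_j\setminus\{i:\ \alpha_i^j\beta_i^j\ge\gamma/(256J|I_j|)\text{ and }\ell_i\le4k_0/|I_j|\}$
\EndFor
\State Let $(x,\alpha)$ be the average of the pairs $(x^j,\alpha^j)$
\State Let $B$ be the stack of the matrices $B_j/(8T)$, padded with zeros to $k$ rows
\State \Return $(x,\alpha,B)$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:round}
Whp, $\textsc{Round}(\gamma)$ computes at most $T$ centers, takes $\Ot(\cT)$ further time, and returns a $\gamma$-rounding.
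\end{lemma}
\begin{proof}
At most a quarter of $I_j$ fails the first test on line 5, by (C2). At most a quarter fails the second, since $\sum_i\ell_i\le k_0$. So $|I_{j+1}|\le|I_j|/2$, and there are at most $T$ rounds.

The pair $(x,\alpha)$ is $\gamma$-good. Applying (C1) at $x'$ and at $x$ gives
\[\|B_j(x'-x)\|_1\le2\|N_j(x'-x)\|_1\le4(F(x')-F^\star)+8\gamma.\]
Summing over $j$ proves (R1).

Let $D=256JT/\gamma$, so that $L=64DTk$. Suppose that row $i$ is removed in round $j$. Then $\alpha_i\ge\alpha_i^j/T>0$, and
\[
|a_i^\top\delta|/\alpha_i\le D|I_j|\,|(N_j\delta)_i|,\qquad \ell_i\le4k_0/|I_j| .
\]
By Lemma~\ref{lem:lewis}, the entries of $A\delta/\alpha$ on the rows removed in round $j$ have
\begin{itemize}
\item $\ell_\infty$ norm at most $8Dk_0\|B_j\delta\|_2$,
\item squared $\ell_2$ norm at most $8D^2mk_0\|B_j\delta\|_2^2$, and
\item $\ell_1$ norm at most $2Dm\|B_j\delta\|_1$.
\end{itemize}
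Now (R2) follows from $\sum_j\|B_j\delta\|_2^2=64T^2\|B\delta\|_2^2$ and $\sum_j\|B_j\delta\|_1=8T\|B\delta\|_1$.
\end{proof}

\subsection{Oracle}\label{sec:oracle}

\begin{definition}[Normalized Game]\label{def:game}
Let $C=\bar AM$ be given by its factors $\bar A\in\R^{m\times n}$ and $M\in\R^{n\times k}$. Let $d\in\R^k$, and let $\Psi$ be simple with bounded domain in $\R^m$. The game $\min_u\max_z\cL(u,z)$, where
\[\cL(u,z)=d^\top u+z^\top Cu-\Psi(z),\]
is \emph{normalized} with respect to a subspace $\cU\subseteq\R^k$ if:
\begin{enumerate}
\item $\|Cu\|_\infty\le\|u\|_2$ and $\|Cu\|_2^2\le\frac mk\|u\|_2^2$ for all $u$, and $\|Cu\|_1\le\frac mk\|u\|_1$ for all $u\in\cU$;
\item there is a saddle point $(u^\star,z^\star)$ with $u^\star\in\cU$, $\|u^\star\|_1\le1$ and $\|z^\star\|_1\le1$.
\end{enumerate}
\end{definition}

Since $u$ is unconstrained, $d+C^\top z^\star=0$, and the value of the game is $\cL^\star=-\Psi(z^\star)$. The following theorem is proved in Section~\ref{sec:game}.

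\begin{theorem}\label{thm:game}
Given a normalized game and $\xi\in(0,1)$ with $1/\xi=\Ot(n)$, we can whp find $\bar u$, $z$ and $e$ in time $\Ot(\cT)$, such that $\|e\|_\infty\le\xi$ and, with $\tau=C\bar u+e$:
\begin{enumerate}
\item[(G1)] $|(d+C^\top z)^\top u'|\le\xi\|u'\|_1$ for all $u'\in\cU$;
\item[(G2)] $-\Psi(z)\ge\cL^\star-\xi$;
\item[(G3)] $d^\top\bar u+\Psi^*(\tau)\le\cL^\star+\xi$;
\item[(G4)] $\Psi^*(\tau)+\Psi(z)-z^\top\tau\le\xi$.
\end{enumerate}
\end{theorem}

\subsection{The Algorithm}\label{sec:center}

To compute a center, we reward rows for staying away from the kink of $|t|$. The reward is a piecewise linear logarithm. For $\mu>0$, let
\[
\chi(a)=\sum_{j=1}^J\min\{2^{-j}a,\mu\},\qquad g(t)=|t|-\chi(|t|).
\]
The function $\chi$ is concave and nondecreasing, with slopes below $1$. So $g$ is convex and $|t|-J\mu\le g(t)\le|t|$. Its conjugate is nonnegative and has domain $[-1,1]$.

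\begin{lemma}\label{lem:dichotomy}
Let $a=\max\{|t|,\mu\}\le2^{J-1}\mu$. If $g(t)+g^*(y)-ty\le\mu/4$, then $a(1-|y|)\ge\mu/16$.
\end{lemma}
\begin{proof}
Let $j\ge1$ be least with $a\le2^{j-1}\mu$, and let $a'=2^j\mu$. Then $j\le J$ and $a'\le4a$. Using $g^*(y)\ge|y|a'-g(a')$ and $ty\le|t|$, we get
\[\mu/4\ge\chi(a')-\chi(|t|)-(1-|y|)a'.\]
The $j$-th term of $\chi$ alone shows that $\chi(a')-\chi(|t|)\ge\mu/2$.
\end{proof}

\begin{lemma}\label{lem:center}
Given a $\Gamma$-rounding with $\eps\Gamma_0\le\Gamma\le2\Gamma_0$ and a nonempty set $I$, we can whp compute a $(\Gamma/2)$-center for $I$ in time $\Ot(\cT)$.
\end{lemma}
\begin{proof}
Let $(x^0,\alpha,B)$ be the rounding. Set
\[
\gamma=\frac\Gamma2,\qquad \mu=\frac{\gamma}{8J|I|},\qquad \eta=\frac1{256J},\qquad r^0=r(x^0),\qquad y^0=\frac{r^0}{\alpha}.
\]
Note that $\eta\Gamma=\mu|I|/16$. Let $g_i=g$ for $i\in I$, and $g_i(t)=|t|$ otherwise. Let $G(x)=c^\top x+\sum_ig_i(r_i(x))$. Its minimum $G^\star$ satisfies $F^\star-J\mu|I|\le G^\star\le F^\star$.

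\emph{The game.} By (R2), $B$ has rank $n$. Compute $B^+$, and substitute
\[
\delta=2\Gamma B^+u,\qquad y=y^0+2\Gamma z/\alpha .
\]
Let $\Omega=4\Gamma^2L$, and define
\[
C=\frac{\mathrm{Diag}(\alpha)^{-1}AB^+}{L},\qquad
d=\frac{2\Gamma}{\Omega}(B^+)^\top(c+A^\top y^0),\qquad
\psi_i(z_i)=\frac{g_i^*(y_i)-y_ir_i^0}{\Omega}.
\]
Then $\Omega\cL(u,z)=c^\top\delta+y^\top r(x^0+\delta)-\sum_ig_i^*(y_i)$, and so $\Omega\cL^\star=G^\star-c^\top x^0$. The function $\Psi$ is simple because $|y^0|\le1$. Let $\cU$ be the range of $B$. The first condition of Definition~\ref{def:game} is (R2).

For the second condition, let $x^\star$ minimize $G$. Choose $y_i^\star\in\partial g_i(r_i(x^\star))$ with $c+A^\top y^\star=0$. Since $F(x^\star)\le F^\star+\Gamma$, (R1) gives $\|B(x^\star-x^0)\|_1\le2\Gamma$. Next, $|\alpha_iy_i^\star-r_i^0|\le\alpha_i-y_i^\star r_i^0$, because the difference of the squares is $(\alpha_i^2-(r_i^0)^2)(1-(y_i^\star)^2)\ge0$. Also $G^\star\le c^\top x^0+(y^\star)^\top r^0$, because $g_i^*\ge0$. Hence
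\[
\|\alpha(y^\star-y^0)\|_1\le c^\top x^0+\|\alpha\|_1-G^\star\le2\Gamma .
\]
So $u^\star=B(x^\star-x^0)/(2\Gamma)$ and $z^\star=\alpha(y^\star-y^0)/(2\Gamma)$ form the required saddle point.

Apply Theorem~\ref{thm:game} with $\xi=\eta\Gamma/\Omega=\eta/(4\Lambda k)$. Let $\delta$ and $y$ correspond to $\bar u$ and $z$. Put $f=2\Gamma L\alpha e$ and $t=r^0+A\delta+f$, so that $|f|\le\eta\alpha$. We have $\Omega z_i\tau_i=(y_i-y_i^0)(t_i-r_i^0)$ and $\Omega\psi_i^*(\tau_i)=g_i(t_i)-y_i^0(t_i-r_i^0)$. Therefore (G1)--(G4) give, in order,
\begin{align}
|(c+A^\top y)^\top\delta'|&\le\eta\|B\delta'\|_1\quad\text{for all }\delta',\label{eq:g1}\\
c^\top x^0+y^\top r^0&\ge G^\star-\eta\Gamma,\label{eq:g2}\\
c^\top(x^0+\delta)+\textstyle\sum_ig_i(t_i)-(y^0)^\top f&\le G^\star+\eta\Gamma,\label{eq:g3}\\
\textstyle\sum_i\big(g_i(t_i)+g_i^*(y_i)-t_iy_i\big)&\le\mu|I|/16.\label{eq:g4}
\end{align}
Let $v_i=\max\{|t_i|,\mu\}$ for $i\in I$, and $v_i=|t_i|$ otherwise. We output
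\[
x'=x^0+\frac{\delta}{1+\eta},\qquad \alpha'=\frac{v+|\eta r^0-f|}{1+\eta},\qquad \beta=1-|y| .
\]

\emph{The pair is $\gamma$-good.} Since $(1+\eta)r(x')=t+\eta r^0-f$, we have $\alpha'\ge|r(x')|$. The convex function $\phi\mapsto|\eta r_i^0-\phi|+y_i^0\phi$ equals $\eta\alpha_i$ at both points $\phi=\pm\eta\alpha_i$. So $|\eta r^0-f|\le\eta\alpha-y^0f$. Also $\|v\|_1\le\sum_ig_i(t_i)+(J+1)\mu|I|$. With \eqref{eq:g3}, these give
\[
(1+\eta)\big(c^\top x'+\|\alpha'\|_1\big)\le G^\star+\eta\Gamma+(J+1)\mu|I|+\eta(F^\star+\Gamma)\le(1+\eta)F^\star+\gamma .
\]

\emph{Condition (C1).} For any $x''$, the inequality $|r_i|\ge y_ir_i+\beta_i|r_i|$ gives
\[
F(x'')\ge c^\top x^0+y^\top r^0+(c+A^\top y)^\top(x''-x^0)+\|\beta\, r(x'')\|_1 .
\]
By \eqref{eq:g1}, \eqref{eq:g2} and (R1),
\[
\|\beta\, r(x'')\|_1\le(1+\eta)(F(x'')-F^\star)+J\mu|I|+2\eta\Gamma\le2(F(x'')-F^\star)+\gamma .
\]

\emph{Condition (C2).} By goodness and \eqref{eq:promise}, $\|\alpha'\|_1\le\|r(x')\|_1+\gamma\le5\Gamma_0$. So $v_i\le10\Gamma_0\le2^{J-1}\mu$, by the choice of $J$. The terms of \eqref{eq:g4} are nonnegative, so at least three quarters of the rows in $I$ contribute at most $\mu/4$. For these rows, Lemma~\ref{lem:dichotomy} gives $\alpha'_i\beta_i\ge\mu/32=\gamma/(256J|I|)$.
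\end{proof}

\subsection{Proof of Theorem~\ref{thm:residual}}

\begin{proof}
By \eqref{eq:promise}, the choice $x=0$, $\alpha=|b|+(\Gamma_0/|I|)\mathbf 1_I$, $\beta=\mathbf 1$ is a $2\Gamma_0$-center for any $I$. So Lemma~\ref{lem:round} gives a $2\Gamma_0$-rounding. Lemmas~\ref{lem:center} and~\ref{lem:round} together turn a $\Gamma$-rounding into a $(\Gamma/2)$-rounding in time $\Ot(\cT)$. After $O(\log(1/\eps))$ repetitions we have $\Gamma\le\eps\Gamma_0$, and we return the point $x$ of the last rounding.
\end{proof}

\section{Speedups for General Matrices via Approximate Products}\label{sec:game}

This section proves Theorem~\ref{thm:game}. By adding zero rows to $C$, with the corresponding $z_i$ fixed to $0$, we may assume that $\rho=m/k\ge1$.

We first define the operator that we work with. Let $V\in\R^{k\times k}$ consist of $k$ independent uniformly random rows of $C$. Let $Q$ be the orthogonal $k\times k$ Walsh--Hadamard matrix with its columns multiplied by random signs, as in \cite{AC09}. For a vector $x$, write
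\[\cH(x)=\sum_i\min\{x_i^2,1\}.\]
Then $\cH(x)\le\min\{\|x\|_1,\|x\|_2^2\}$ and $\cH(x+x')\le2\cH(x)+2\cH(x')$. The next lemma is proved in Appendix~\ref{app}, and we assume its conclusions from now on.

\begin{lemma}\label{lem:random}
For some $\Lambda_0=O(\log(m/\eps))$, the following hold whp:
\begin{enumerate}
\item[(a)] $\|V\|_{\rm op}^2\le\Lambda_0-1$;
\item[(b)] $\|Vu\|_1\le\Lambda_0\|u\|_1$ for all $u\in\cU$;
\item[(c)] $\cH(Cu)\le2\rho\big(\cH(Vu)+\Lambda_0\|u\|_1\big)$ for all $u\in\mathbb Z^k$;
\item[(d)] every entry of $Q$ and of $CQ^\top$ has square at most $\Lambda_0/k$.
\end{enumerate}
\end{lemma}

We give the minimizing player extra variables $t\in\R^k$, and write $v=(u,t)$ and $\zeta=(v,z)$. Define the matrices $E$ and $K$ by
\[
Ev=\Lambda_0^{-1/2}(Vu-t),\qquad K\zeta=\Big(E^\top Ev+(C^\top z,0),\ \ C(C^\top z-u)\Big).
\]
Then $\|E\|_{\rm op}\le1$, every entry of $K$ has absolute value at most $1$, and
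\[\zeta^\top K\zeta=\|Ev\|_2^2+\|C^\top z\|_2^2\ge0 .\]
We never form $K$. An exact product $K\zeta$ takes $\Ot(mn)$ time using the factors of $C$.

\subsection{Approximate Products}

\begin{lemma}\label{lem:apply}
After $\Ot(mn+n^\omega)$ preprocessing time, we can implement a procedure $\textsc{Apply}(\zeta,\eps_0,\sigma)$ with the following guarantee. If $1\le\sigma\le\poly(m/\eps)$ and
\[\|\zeta\|_1\le\sigma\eps_0,\qquad \zeta^\top K\zeta\le\sigma\eps_0^2,\]
then it returns $K\zeta$ up to error $\eps_0$ in $\ell_\infty$, in time $\Ot(m\sigma)$. This holds whp for $\poly(m/\eps)$ calls, each of which may depend on the earlier answers.
\end{lemma}
\begin{proof}
Let $\Lambda_1=10\sqrt{\Lambda_0}$. It suffices to achieve error $5\Lambda_1$ when $\|\zeta\|_1\le\sigma$ and $\zeta^\top K\zeta\le\sigma$. For the general case, apply this to $5\Lambda_1\zeta/\eps_0$ with $25\Lambda_1^2\sigma$ in place of $\sigma$.

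\emph{One trial.} Using fresh randomness, round each entry of $v$ to an adjacent integer and each entry of $z$ to an adjacent multiple of $1/\rho$, independently and without bias. Call the results $\hat v=(\hat u,\hat t)$ and $\hat z$. Then $\E\|\hat v\|_1\le\sigma$, and
\[\mathrm{Var}(\hat v_j)\le\min\{1,|v_j|\},\qquad\mathrm{Var}(\hat z_i)\le\min\{\rho^{-2},|z_i|/\rho\}.\]
Whp $\hat v$ has $\Ot(\sigma)$ nonzero entries and $\hat z$ has $\Ot(\rho\sigma)$. Let $w=QC^\top\hat z$. The variance bounds give $\E\|w\|_2^2\le2\sigma$ and $\E\|E\hat v\|_2^2\le2\sigma$.

Draw $q=\lceil\rho\sigma\rceil$ independent uniform indices $j\in[k]$, and let $\hat w$ be the sum of the corresponding vectors $(k/q)w_je_j$, where $e_j$ is the $j$-th unit vector. The vectors
\[
X=E^\top E\hat v+(Q^\top\hat w,0),\qquad Y=C(Q^\top\hat w-\hat u)
\]
are unbiased estimates of the two blocks of $K\zeta$.

Each entry of $X$ and $Y$ has variance at most $4\Lambda_0$. Rounding $v$ contributes at most $1$, because the rows of $E^\top E$ and $C$ have norm at most $1$. Rounding $z$ contributes at most $1$, because the rows of $C^\top$ and $CC^\top$ have squared norm at most $\rho$. Sampling contributes at most $\Lambda_0\E\|w\|_2^2/q\le2\Lambda_0$, by Lemma~\ref{lem:random}(d). By Chebyshev's inequality, a given entry has error at most $\Lambda_1-1$ with probability at least $19/20$.

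\emph{Few entries of $Y$ are large.} We have $\cH(V\hat u)\le2\Lambda_0\|E\hat v\|_2^2+2\|\hat t\|_1$. Since $\hat u$ is an integer vector, Lemma~\ref{lem:random}(c) gives
\begin{equation}\label{eq:tukey}
\E\,\cH(C\hat u)\le14\Lambda_0\rho\sigma .
\end{equation}
Also $\E\|CQ^\top\hat w\|_2^2\le\rho(1+k/q)\E\|w\|_2^2\le2\rho\sigma+2k$. Hence $\E\,\cH(Y)\le36\Lambda_0\max\{\rho\sigma,k\}$.

We estimate $Y$ with a CountSketch \cite{CCF04}. Let $b$ be the least power of two with $b\ge1440\Lambda_0\max\{\rho\sigma,k\}$. Let $S\in\R^{b\times m}$ have a single random sign in each column, in a uniformly random row, and put $\tilde Y=S^\top SY$. Fix $Y$ and $i$. The probability that $i$ shares a row of $S$ with another entry of magnitude at least $1$ is at most $\cH(Y)/b$. The smaller entries contribute noise with second moment at most $\cH(Y)/b$. So $|\tilde Y_i-Y_i|>1$ has probability at most $2\E\,\cH(Y)/b\le1/20$.

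\emph{The answer.} Run $O(\log(m/\eps))$ independent trials, each with its own matrix $S$, and take entrywise medians. Whp the medians of $X$, of $Y$ and of $\tilde Y$ are all within $\Lambda_1$ of the corresponding entries of $K\zeta$.

For the first block, return the median of $X$. For each row $i$ where the median of $\tilde Y_i$ has magnitude at least $2\Lambda_1$, compute $Y_i$ exactly in every trial, and return its median if that has magnitude at least $4\Lambda_1$. Return $0$ in all other rows. The error is at most $5\Lambda_1$.

\emph{Adaptivity.} The matrices $S$ are drawn during preprocessing, one for each trial number and each value of $b$, and are reused across calls. Consider an ideal procedure that computes the median of every $Y_i$ exactly and zeroes those of magnitude below $4\Lambda_1$. It does not use the matrices $S$, so the calls made in an ideal run are independent of them. The analysis above therefore applies to all these calls whp. On that event, each row that we skip has median of $Y_i$ below $4\Lambda_1$ in magnitude. So our answers equal the ideal ones, and by induction the two runs coincide.

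\emph{Running time.} We precompute $E^\top E$, $MQ^\top$, and the nonzero rows of $S\bar A$ for every $S$. For the smallest value of $b$, which is $\Ot(k)$, we also precompute $SC$ and $SCQ^\top$. This takes $\Ot(mn+n^\omega)$ time.

In a trial, we compute $\bar A^\top\hat z$, the $q$ sampled entries of $w=(MQ^\top)^\top\bar A^\top\hat z$, the vector $X$, and $\delta=MQ^\top\hat w-M\hat u$. By sparsity this takes $\Ot(k\rho\sigma)=\Ot(m\sigma)$ time. If $\rho\sigma>k$, we compute $SY=(S\bar A)\delta$ in $O(bn)=\Ot(m\sigma)$ time. Otherwise we compute $SY=(SCQ^\top)\hat w-(SC)\hat u$ in $\Ot(k\rho\sigma)$ time.

An exact entry $Y_i=(\bar A\delta)_i$ takes $O(n)$ time. We only need it when $|(CC^\top z-Cu)_i|\ge\Lambda_1\ge4$. At most $\rho\sigma$ rows have $|(CC^\top z)_i|\ge1$. If $|(Cu)_i|\ge3$, then $|(C\hat u)_i|\ge1$ with probability at least $3/4$, so by \eqref{eq:tukey} there are $\Ot(\rho\sigma)$ such rows. The exact entries therefore take $\Ot(m\sigma)$ time in total.
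\end{proof}

\subsection{The Recursion}

Let $h$ be a closed convex function of $\zeta$ that is $(1/s)$-strongly convex with respect to $\|\cdot\|_1$, where $2\le s\le\poly(m/\eps)$. Suppose that $\nabla h^*$ takes $\Ot(m)$ time, and let $\cG$ be the Fenchel gap of $h$. Set $\lambda=2^{\lceil\sqrt{\log_2s}\,\rceil}$.

The procedure \textsc{Reduce} looks for a point $x$ that is nearly a best response to $\theta_0-\kappa K(x-x_0)$. Each step moves a $1/\lambda$ fraction of the way toward a point $y$ that is nearly a best response \emph{after} the move. Finding $y$ is a problem of the same kind, with $\kappa/\lambda$ in place of $\kappa$.

\begin{algorithm}[h]
\caption{$\textsc{Reduce}(x_0,\theta_0,\Gamma,\kappa)$}
\begin{algorithmic}[1]
\If{$\kappa s\le1/4$} \Return $\nabla h^*(\theta_0)$\EndIf
\State $x\gets x_0$, \quad $\eps_0\gets\sqrt{\Gamma/(256\lambda s)}$
\For{$4\lambda$ iterations}
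\State $y\gets x$
\For{$j=0,\dots,\log_2(32\lambda)-1$}
\State $\tilde\theta\gets\theta_0-\textsc{Apply}\big(\kappa(x+(y-x)/\lambda-x_0),\ \eps_0,\ 768\lambda\kappa s\big)$
\State $y\gets\textsc{Reduce}(y,\ \tilde\theta,\ 2^{1-j}\Gamma,\ \kappa/\lambda)$
\EndFor
\State $x\gets x+(y-x)/\lambda$
\EndFor
\State \Return $x$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:reduce}
If $0<\kappa\le1$ and $\cG(x_0,\theta_0)\le\Gamma$, then whp \textsc{Reduce} returns $x$ with
\[\cG\big(x,\theta_0-\kappa K(x-x_0)\big)\le\Gamma/16\]
in time $\Ot(ms^{1+o(1)})$.
\end{lemma}
\begin{proof}
Write $\theta(x)=\theta_0-\kappa K(x-x_0)$ and $\gap(x)=\cG(x,\theta(x))$. We induct on the depth of the recursion. In the base case, Lemma~\ref{lem:fenchel}(a) gives $\|x-x_0\|_1^2\le2s\Gamma$. Since $\cG(x,\theta_0)=0$ and the entries of $K$ are at most $1$, part (b) gives $\gap(x)\le\kappa^2s^2\Gamma\le\Gamma/16$.

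\emph{One step.} For any $x$ and $y$, let $x^+=x+(y-x)/\lambda$ and $\gap'(y)=\cG(y,\theta(x^+))$. We have
\[(\theta(x^+)-\theta(x))^\top(y-x)=-\tfrac\kappa\lambda(y-x)^\top K(y-x)\le0.\]
So Lemma~\ref{lem:fenchel}(c)\ gives $\cG(x,\theta(x^+))\le\gap(x)+\gap'(y)$. By convexity of $\cG$ in its first argument,
\begin{equation}\label{eq:step}
\gap(x^+)\le(1-1/\lambda)\,\gap(x)+\gap'(y).
\end{equation}

\emph{The inner loop.} Suppose $\gap(x)\le\Gamma$. We show that $\gap'(y)\le\Gamma_j:=2^{-j}\Gamma$ after $j$ inner iterations. For $j=0$ this holds because $\gap'(x)=\gap(x)$. Assume it for $j$.

We first check that the call to \textsc{Apply} is valid. By \eqref{eq:step}, $\gap(x^+)\le2\Gamma$. Let $\Delta=x^+-x_0$. Lemma~\ref{lem:fenchel}(c) gives
\[
\kappa\,\Delta^\top K\Delta+\cG(x^+,\theta_0)\le\gap(x_0)+\gap(x^+)\le3\Gamma .
\]
Part (a) then gives $\|\Delta\|_1\le\sqrt{2s\Gamma}+\sqrt{6s\Gamma}\le4\sqrt{s\Gamma}$. Thus
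\[\|\kappa\Delta\|_1\le64\sqrt\lambda\,\kappa s\,\eps_0,\qquad(\kappa\Delta)^\top K(\kappa\Delta)\le768\lambda\kappa s\,\eps_0^2,\]
as required.

So $\|\tilde\theta-\theta(x^+)\|_\infty\le\eps_0$, and $\sqrt{s/2}\,\eps_0\le\frac14\sqrt{\Gamma_j}$. By part (b), $\cG(y,\tilde\theta)\le2\Gamma_j$. Hence the recursive call is valid too, and it returns $y'$ with $\cG\big(y',\tilde\theta-\frac\kappa\lambda K(y'-y)\big)\le\Gamma_j/8$. Removing the error in $\tilde\theta$ by part (b), we get
\[\gap'(y')\le(1/\sqrt8+1/4)^2\,\Gamma_j\le\Gamma_{j+1}.\]

\emph{The outer loop.} The inner loop ends with $\gap'(y)\le\Gamma/(32\lambda)$. By \eqref{eq:step}, $\gap(x)\le\Gamma$ is preserved, and after $4\lambda$ iterations $\gap(x)\le e^{-4}\Gamma+\Gamma/32\le\Gamma/16$.

\emph{Running time.} Let $\nu=4\log_2(32\lambda)$. The depth is at most $D=\lceil\log_\lambda4s\rceil$. At depth $j$ there are $(\lambda\nu)^{j+1}$ calls to \textsc{Apply}, each costing $\Ot(m\lambda s/\lambda^j)$. There are at most $(\lambda\nu)^D\le4\lambda s\nu^D$ base cases, each costing $\Ot(m)$. The total is $\Ot(ms\lambda^2\nu^D)$, and $\lambda^2\nu^D=2^{O(\sqrt{\log s}\,\log\log 4s)}$.
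\end{proof}

\subsection{Proof of Theorem~\ref{thm:game}}

\begin{proof}
Apply Lemma~\ref{lem:reg} with accuracy $\xi/9$ twice: to the zero function of $v$ with radius $2+2\Lambda_0$, and to $\Psi(z)$ with radius $2$. Let $h(\zeta)$ be the sum of the two results. It is $(1/s)$-strongly convex with $s=\Ot(1/\xi)=\Ot(n)$.

Let $\theta^\circ=-((d,0),Cd)$. Since $d=-C^\top z^\star$, we have $\|d\|_2\le1$ and $\|\theta^\circ\|_\infty\le1$. By Lemma~\ref{lem:fenchel}(b), the point $\zeta=\nabla h^*(0)$ has $\cG(\zeta,\theta^\circ-K\zeta)=\Ot(s)$. We alternate exact evaluations of $\theta^\circ-K\zeta$ with calls to \textsc{Reduce} at $\kappa=1$. After $O(\log(m/\eps))$ calls, and time $\Ot(\cT)$, we have $\cG(\zeta,\theta^\circ-K\zeta)\le\xi/9$.

Write $\zeta=(v,z)$ with $v=(u,t)$, and set $w=d+C^\top z$, $\bar u=u-w$ and $\xi_0=\xi/3$. Expanding the Fenchel gap shows that every $(v',z')$ in the domain of $h$, with $v'=(u',t')$, satisfies
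\begin{equation}\label{eq:vi}
(Ev)^\top E(v-v')+w^\top(u-u')+(z'-z)^\top C\bar u+\Psi(z)-\Psi(z')\le\xi_0 .
\end{equation}
Let $u'\in\cU$ with $\|u'\|_1\le2$. By Lemma~\ref{lem:random}(b) we may take $v'=(u',Vu')$, and then $Ev'=0$. Since $w^\top u\ge w^\top\bar u=d^\top\bar u+z^\top C\bar u$, we obtain
\begin{equation}\label{eq:saddle}
\cL(\bar u,z')-\cL(u',z)\le\xi_0\qquad\text{whenever }\|z'\|_1\le2.
\end{equation}

\emph{Dual guarantees.} Take $z'=z^\star$ in \eqref{eq:saddle} to get $\cL(u',z)\ge\cL^\star-\xi_0$. With $u'=0$, this is (G2). Subtracting $\cL(u^\star,z)\le\cL^\star$ gives $w^\top(u'-u^\star)\ge-\xi_0$. As $u'-u^\star$ can be any point of the unit $\ell_1$ ball of $\cU$, (G1) follows.

\emph{Primal guarantees.} By linear programming duality, there is $e^0$ such that
\[
P:=\max_{\|z'\|_1\le2}\big(z'^\top C\bar u-\Psi(z')\big)=\Psi^*(C\bar u+e^0)+2\|e^0\|_\infty .
\]
Taking $u'=u^\star$ in \eqref{eq:saddle} gives $d^\top\bar u+P\le\cL^\star+\xi_0$. On the other hand,
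\[d^\top\bar u+\Psi^*(C\bar u+e^0)\ge\cL(\bar u,z^\star)+(z^\star)^\top e^0\ge\cL^\star-\|e^0\|_\infty.\]
Hence $\|e^0\|_\infty\le\xi_0$.

We compute $e$ by minimizing $\Psi^*(C\bar u+e)$ over $[-\xi_0,\xi_0]^m$, one coordinate at a time. Then $\Psi^*(\tau)\le P$, which gives (G3). Finally, \eqref{eq:vi} with $v'=v$ gives $P+\Psi(z)-z^\top C\bar u\le\xi_0$. Since $|z^\top e|\le2\xi_0$, (G4) follows.
\end{proof}

\section{Other Regression Formulations}

We now deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:refine}. It suffices to reach the factor $1+O(\eps)$. All $\ell_p$ norms with $p\ge\ln(3m)/\eps$ are within a factor $e^\eps$ of each other, so we may assume $p\le\ln(3m)/\eps$.

We begin with a crude solution. Let $S$ be a sparse subspace embedding \cite{NN13}. It has $\Ot(n)$ rows, its columns are unit vectors with $\Ot(1)$ nonzero entries, and whp $\|SA\delta\|_2\ge\frac12\|A\delta\|_2$ for all $\delta$. Then $\Pi=A(SA)^+S$ is a projection onto the range of $A$ with $\|\Pi\|_{\rm op}\le2\sqrt m$. After $\Ot(mn+n^\omega)$ preprocessing, $\Pi$ and $\Pi^\top$ can be applied in $\Ot(mn)$ time.

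For \eqref{eq:over}, replace $d$ by $d-\Pi d$, after which $\OPT\le\|d\|_p\le\poly(m)\,\OPT$. For \eqref{eq:main}, let $x^0=S^\top((SA)^+)^\top b$. This point is feasible and equals $\Pi^\top x^\star$ for an optimal $x^\star$, so $\OPT\le\|x^0\|_p\le\poly(m)\,\OPT$.

We now binary search for $\OPT$, rescaling so that the current guess is $1$. We may then assume that $\|d\|_\infty$ and $\|x^0\|_\infty$ are at most $\poly(m)$. It remains to find a solution of value $1+O(\eps)$ when $\OPT\le1-\eps$. For other guesses, we stop the algorithm at its time bound and check its output.

\subsection{Overconstrained regression}

Let $\phi(t)=|t|^p$ for $|t|\le1$, and $\phi(t)=1+p(|t|-1)$ otherwise. This function is convex and $p$-Lipschitz. With $t=Ax-d$, the minimum of $\sum_i\phi(t_i)$ is at most $1$. So its minimizers have $\|t\|_\infty\le1$ and $\|Ax\|_\infty\le\poly(m)$.

Theorem~\ref{thm:refine} finds $x$ with $\sum_i\phi(t_i)\le1+\eps$. Then $|t_i|\le1+\eps/p$, so $|t_i|^p\le e^\eps\phi(t_i)$ for all $i$. Hence $\|Ax-d\|_p\le e^{2\eps}$.

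\subsection{Affine constraints}

As in \cite{AKPS19}, we solve a dual problem and read the solution off its gradient. We smooth the dual first so that this works for every $p$. Let
\[f_0(t)=\max_{|x|\le1}\big(xt-|x|^p/p\big),\]
and let $f(t)$ be the average of $f_0$ over $[t-\eta,t+\eta]$, where $\eta=\eps/(4pm)$. Both functions have closed forms and are convex and $1$-Lipschitz. Moreover $|t|-1\le f_0\le f\le f_0+\eta$, and $f'$ is $(1/\eta)$-Lipschitz. For $t$ in the range of $A$, define
\[
D(t)=\sum_if(t_i)-(x^0)^\top t=\sum_if(t_i)-(x^\star)^\top t .
\]
Since $\|x^\star\|_p\le1-\eps$, we have $D(t)\ge\eps\|t\|_1-m$ and $D(t)\ge-\|x^\star\|_p^p/p\ge-1/p$. Also $D(0)\le1$. So $D$ attains its minimum, and every point within $1$ of the minimum has $\|t\|_1\le3m/\eps$.

Use Theorem~\ref{thm:refine} to minimize $D$ to additive error $\delta_0$, a sufficiently high power of $\eps/m$. Let $\tilde x_i=f'(t_i)\in[-1,1]$, and let $\varrho$ be the orthogonal projection of $\nabla D(t)=\tilde x-x^0$ onto the range of $A$. Smoothness gives $\|\varrho\|_2^2\le2\delta_0/\eta$. Since $f^*\ge f_0^*-\eta$,
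\[
\frac{\|\tilde x\|_p^p}{p}-m\eta\le\sum_if^*(\tilde x_i)=\varrho^\top t-D(t)\le\|\varrho\|_2\|t\|_2+\frac1p .
\]
Hence $\|\tilde x\|_p\le1+\eps/2$. The point $x=\tilde x-\Pi^\top(\tilde x-x^0)=\tilde x-\Pi^\top\varrho$ satisfies $A^\top x=b$ exactly, and $\|x\|_p\le\|\tilde x\|_p+2m\|\varrho\|_2\le1+\eps$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Linear programs}

\begin{corollary}\label{cor:lp}
Suppose that $\min\{c^\top x:Ax\le b\}$ has an optimal solution $x^\star$ with $\|Ax^\star\|_\infty\le R$, and optimal dual multipliers $y^\star$ with $\|y^\star\|_\infty\le L$. Given $L$ and $R$, we can whp find $x$ with
\[Ax\le b+\eps R\mathbf 1,\qquad c^\top x\le c^\top x^\star+\eps LR\]
in time $\Ot(mn^{1+o(1)}+n^\omega)$.
\end{corollary}
\begin{proof}
Let $\Phi(x)=c^\top x+2L\sum_i(a_i^\top x-b_i)_+$. Duality gives $\Phi(x)\ge c^\top x^\star+L\sum_i(a_i^\top x-b_i)_+$. So $x^\star$ minimizes $\Phi$, and it suffices to minimize $\Phi$ to error $\eps LR$. Treat $c^\top x$ as one more row $c/(mL)$ with the loss $t\mapsto mLt$. Since $c=-A^\top y^\star$, we have $|c^\top x^\star|\le mLR$. Now apply Theorem~\ref{thm:refine} with Lipschitz constant $2mL$ and accuracy $\eps/(2m)$.
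\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\subsection{Proofs from Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:lewis}]
Discard the zero rows of $N$. Its $\ell_1$ Lewis weights $w_i$ are defined by requiring $w_i$ to be the leverage score of row $i$ of $\mathrm{Diag}(w)^{-1/2}N$. They sum to at most $n$. We use two results of \cite{CP15}.
\begin{itemize}
\item The weights can be approximated to a constant factor by $\Ot(1)$ computations of approximate leverage scores. Each takes $\Ot(mn+n^\omega)$ time \cite{CLM15}.
\item Let $\ell_i\ge c\,w_i\log(m/\eps)$ for a large constant $c$, with integer sum $k'\le\poly(m/\eps)$. Let $B$ have $k'$ independent rows, each equal to $N_i/\ell_i$ with probability $\ell_i/k'$. Then whp $\frac12\|N\delta\|_1\le\|B\delta\|_1\le2\|N\delta\|_1$ for all $\delta$.
\end{itemize}
Take each $\ell_i$ within a constant factor of this lower bound, and pad $B$ with zero rows. The leverage scores of $N'=\mathrm{Diag}(\ell)^{-1/2}N$ are then $O(w_i)$, and $B$ samples the rows $N_i'/\sqrt{\ell_i}$. The matrix Chernoff bound \cite{Tro12} gives $\|N'\delta\|_2^2\le2\|B\delta\|_2^2$, which is the second claim. Row $i$ of $N'$ has leverage score at most $\ell_i$, so $(N\delta)_i^2/\ell_i\le\ell_i\|N'\delta\|_2^2$. This gives the third claim.
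\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fenchel}]
The function $\cG(\cdot,\theta)$ is $(1/s)$-strongly convex and has minimum $0$ at $\nabla h^*(\theta)$, which gives (a). The conjugate $h^*$ is $s$-smooth with respect to $\|\cdot\|_\infty$. So, for $e=\theta'-\theta$,
\[\cG(x,\theta')\le\cG(x,\theta)+\|\nabla h^*(\theta)-x\|_1\|e\|_\infty+\tfrac s2\|e\|_\infty^2,\]
and (b) follows from (a). Part (c) follows by expanding both sides.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Split the pieces of every $\psi_i$ at $0$. A piece $a$ has a coordinate $i(a)$, a length $l_a\in(0,\infty]$, a sign $\varsigma_a$ giving its side of $0$, and a slope $c_a$ measured in the direction away from $0$. Let $\mathcal P$ be the set of probability vectors $\pi$, on the pieces and one extra index $\circ$, with $R\pi_a\le l_a$ for every piece. Define
\[
z(\pi)_i=R\sum_{a:\,i(a)=i}\varsigma_a\pi_a,\qquad \mathrm{cost}(\pi)=\Psi(0)+R\sum_ac_a\pi_a .
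\]
The image of $\mathcal P$ under $z(\cdot)$ is the required domain. By convexity, the cheapest way to represent $z_i$ fills the pieces in order from $0$. So $\Psi(z)=\min\{\mathrm{cost}(\pi):z(\pi)=z\}$ on this domain.

Let $N\ge2$ bound the number of indices, let $\eta=\xi/\ln N$, and set
\[
h(z)=\min\Big\{\mathrm{cost}(\pi)+\eta\sum_a\pi_a\ln\pi_a:\ \pi\in\mathcal P,\ z(\pi)=z\Big\},
\]
where the sum includes $\circ$. Then $\Psi-\xi\le h\le\Psi$. Negative entropy is $1$-strongly convex with respect to $\|\cdot\|_1$, and $\|z(\pi)-z(\pi')\|_1\le R\|\pi-\pi'\|_1$. So $h$ is $(\eta/R^2)$-strongly convex.

Finally, $\nabla h^*(\theta)=z(\pi)$, where $\pi_\circ=\nu$ and
\[\pi_a=\min\big\{l_a/R,\ \nu\exp\big(R(\varsigma_a\theta_{i(a)}-c_a)/\eta\big)\big\}.\]
The total mass is increasing and piecewise linear in $\nu$. The value of $\nu$ that makes it $1$ is found by sorting the breakpoints.
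\end{proof}

\subsection{Proofs from Section~\ref{sec:game}}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
Let $c^1,\dots,c^k$ be the rows of $V$. They have Euclidean norm at most $1$, and $\E V^\top V=C^\top C/\rho$ has operator norm at most $1$. So (a) follows from the matrix Chernoff bound \cite{Tro12}.

For (b), let $Z$ be the supremum of $\|Vu\|_1-\E\|Vu\|_1$ over $u\in\cU$ with $\|u\|_1\le1$. For such $u$ we have $\E\|Vu\|_1=\|Cu\|_1/\rho\le1$. Let $\varsigma_j$ be independent random signs. Symmetrization and the contraction principle \cite[Lemma 6.3 and Theorem 4.12]{LT91} give
\[
\E e^{Z/4}\le\E\exp\Big\|\sum_j\varsigma_jc^j\Big\|_\infty\le2\sum_{l=1}^k\big(\E\cosh c^1_l\big)^k\le2ek .
\]
The last step uses $\cosh x\le1+x^2$ for $|x|\le1$, and $\E(c_l^1)^2\le1/k$. Markov's inequality now gives (b).

For (c), fix $u\in\mathbb Z^k$ with $\|u\|_1=j\ge1$. The quantity $\cH(Vu)$ is a sum of independent variables in $[0,1]$, with mean $\mu=\cH(Cu)/\rho$. Hence $\E e^{-\cH(Vu)}\le e^{-\mu/2}$, and
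\[\Pr\big[\cH(Vu)<\mu/2-\Lambda_0j\big]\le e^{-\Lambda_0j}.\]
There are at most $(2k)^j$ such vectors $u$, so a union bound over $u$ and $j$ gives (c).

For (d), the entries of $Q$ are $\pm k^{-1/2}$. Each entry of $CQ^\top$ is a sum of independent random signs with coefficients of Euclidean norm at most $k^{-1/2}$, so Hoeffding's inequality applies.
\end{proof}

\end{document}
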